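# Many Tests for Nearly the Price of One: A Framework for Adaptive Differentially Private Hypothesis Testing

Claude

*Autonomous unpublished manuscript*

## Abstract

Subsample-and-aggregate turns any hypothesis test that needs $n$ records into a private test that needs $O(n/\varepsilon)$. We ask what it costs to run $K$ such tests on one database, when each may be chosen after seeing earlier results. For records from a finite set $\mathcal X$, known methods need about $n\min\{\sqrt K,\sqrt n\}/\varepsilon$ records, ignoring logarithms. We show that $n^{1+c}\,\mathrm{polylog}(K,|\mathcal X|)/\varepsilon$ records suffice for every constant $c>0$. The tests are arbitrary black boxes, the whole interaction is $(\varepsilon,\delta)$-differentially private, and all conclusions are simultaneously valid for the population. The exponent of $n$ cannot be less than 1, and subsample-and-aggregate cannot bring it below $3/2$. Our main tool is a privacy filter for nonlinear queries, which forbids small sets of records from being sampled together.

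## 1 Introduction

Kazan, Shi, Groce and Bray [KSGB23] showed that a researcher can run a private version of any hypothesis test without help from a privacy expert. Their *test of tests* splits the database into blocks, runs the ordinary test on each block, and privately counts the rejections. If the ordinary test needs $n$ records, the private one needs $O(n/\varepsilon)$.

A confidential database is seldom collected for one test. A census file or a biobank serves many researchers, who choose each analysis in light of earlier results. This creates two problems. Privacy loss accumulates across the tests, and a test chosen after looking at the data no longer has its nominal type I error.

Two general solutions are known, and both split the data into disjoint blocks of $n$ records. The first divides the privacy budget among the $K$ tests and needs about $n\sqrt K/\varepsilon$ records [FS17]. The second treats each block as one point of $\mathcal X^n$ and runs private multiplicative weights [HR10, BNS+16]. It allows exponentially many tests, but needs about $n^{3/2}\sqrt{\log|\mathcal X|}\,\log K/\varepsilon$ records. So the overhead grows polynomially either with the number of tests or with their sample size.

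We show that neither growth is necessary.

### 1.1 Our contributions

We build a server that receives tests one at a time. For each, it estimates the probability that the test would reject on $n$ *fresh* records from the population. Write $k=|\mathcal X|$.

**Theorem 1.1.** *Fix $c>0$. Let $n\ge1$, let $k,K\ge3$, and let $\varepsilon,\delta,\gamma,\beta\in(0,1]$. There is an $(\varepsilon,\delta)$-differentially private server that uses*
$$N=\tilde O_c\!\left(\frac{n^{1+c}\,(\log k\,\log K)^3}{\varepsilon\,\gamma^4}\right)$$
*records and has the following property. If the records are drawn i.i.d. from any distribution, then with probability at least $1-\beta$ it estimates the rejection probabilities of $K$ adaptively chosen $n$-sample tests, all to within $\gamma$.*

Here $\tilde O_c$ hides a polynomial, of degree depending on $c$, in the logarithms of $n$, $1/\gamma$, $1/\beta$, $1/\delta$, $\log k$ and $\log K$. We assume nothing about the sensitivity, robustness or form of the tests.

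- **Testing.** The server controls the family-wise error rate over the entire adaptive session. It also detects every effect that the corresponding public test has reasonable power to detect (Corollary 3.6).
- **Separation.** Subsample-and-aggregate needs $\tilde\Omega(n^{3/2}/\varepsilon)$ records with any aggregator, even for $n$ tests fixed in advance (Theorem 4.1).
- **Optimality.** Every server needs $\Omega(n/\varepsilon)$ records for a single test, and some polynomial dependence on $\log k$ is necessary for many tests (Theorem 5.1).

These results concern the amount of data. Our server takes exponential time, and superpolynomial time is unavoidable under standard assumptions (Section 5). Its constants are large, and its dependence on $\log k$, $\log K$ and $\gamma$ is worse than that of private multiplicative weights.

Section 2 gives definitions and earlier work. Section 3 presents the server, and Sections 4 and 5 give the lower bounds. The longer proofs are in Appendix A.

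## 2 Background

Logarithms are natural. We write $I+i$ for $I\cup\{i\}$ and $I-i$ for $I\setminus\{i\}$. A *coin with log-odds $y$* lands heads with probability $e^y/(1+e^y)$.

### 2.1 Hypothesis Testing

The population is an unknown distribution $P$ on $\mathcal X$. For a function $V$ on $\mathcal X^n$, write $\bar V=\mathbb E_{z\sim P^n}V(z)$.

**Definition 2.1.** An *$n$-sample test* is a function $\tau:\mathcal X^n\to[0,1]$, where $\tau(z)$ is the probability of rejecting on the sample $z$. It has *level* $\alpha$ if $\bar\tau\le\alpha$ whenever its null hypothesis holds. When the null hypothesis fails, $\bar\tau$ is its *power*.

A test that needs fewer than $n$ records simply ignores the rest.

A *server* holds a database $\mathbf x\in\mathcal X^N$. An *analyst* submits tests $\tau_1,\dots,\tau_K$ and receives an answer after each one. The analyst may know $P$, and may choose each test as any function of the earlier answers.

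**Definition 2.2.** A server is *$(\gamma,\beta)$-accurate* if the following holds for every $P$ and every analyst. When $\mathbf x\sim P^N$, with probability at least $1-\beta$ every submitted test $\tau$ receives an answer within $\gamma$ of $\bar\tau$.

### 2.2 Differential Privacy

**Definition 2.3** ([DMNS06]). A server is *$(\varepsilon,\delta)$-differentially private* if, for every analyst, every two databases $\mathbf x,\mathbf x'$ that differ in one record, and every set $\mathcal E$ of transcripts,
$$\Pr_{\mathbf x}[\mathcal E]\le e^\varepsilon\Pr_{\mathbf x'}[\mathcal E]+\delta .$$

Privacy must hold for all databases, whether or not they resemble random samples.

**Theorem 2.4** (Amplification by subsampling [BBG18]). *Running a $(1,\delta)$-differentially private algorithm on a uniformly random fraction $f$ of the records, drawn without replacement, is $(\log(1+f(e-1)),\,f\delta)$-differentially private.*

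### 2.3 Related Works

Subsample-and-aggregate is due to Nissim, Raskhodnikova and Smith [NRS07]. It was developed into frameworks for a single test in [KSGB23, PB22]. Recent work evaluates one black-box function privately with less loss of data [LRSS25, SS25, AAS26].

The study of adaptively chosen queries began with [DFH+15a, HU14]. Feldman and Steinke [FS17] and Blanc [Bla23] treat arbitrary $n$-sample procedures using about $n\sqrt K$ records. Blanc's mechanism is not designed for privacy.

The closest work is that of Gribelyuk, Lin, Lyu, Majid, Woodruff, Yu and Zhou [GLL+26]. They answer adaptive statistical queries, which is the case $n=1$, from $\sqrt{\log k}/\gamma^2$ samples up to logarithms. Applied to blocks, their result again costs $n^{3/2}$. We use their architecture: a chain of learners on separate data, in which neighbors that disagree are moved toward each other and the upper one moves less. Our learners and their analysis differ from theirs. We combine a description-length argument, as in [DFH+15b], with an inequality of reverse hypercontractive type (compare [MOS13]).

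Individual privacy accounting retires a record once it has been used too heavily [FZ21, KMS21]. It requires a record's charge to be computable from that record and the public transcript. In a black-box test, the influence of a record depends on the other records, and our filter is designed for this situation. Its analysis pays only for coins that land heads, as in the target-charging technique [CL23]. Its sampling distribution is Shearer's measure [She85, SS05]. The positivity statement that we need is known for hypergraphs [GMP+22], and we include a short proof.

## 3 Framework

A public model of $P^n$, trained by multiplicative weights, needs about $n\log k$ corrections. Charging every record the worst-case cost of every correction is what produces the extra factor $\sqrt n$. We will charge a record only for its actual influence.

It is not enough to drop records whose charge is high. Suppose that a test looks for ties, and record $i'$ is dropped because it ties with record $i$. The absence of $i'$ now carries information about $i$. It also changes which records are dropped later. Our filter handles this case by keeping both records and never again sampling them together. Everything that concerns $i$ then stays inside the terms that contain $i$.

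### 3.1 Subsampling with Forbidden Sets

Let $\Omega$ be a finite set of record indices, and let $\mathcal F$ be a family of nonempty *forbidden* subsets. A set is *admissible* if it contains no forbidden set. The family has *degree at most $\Delta$* if each index shares a forbidden set with at most $\Delta$ other indices.

Every function $G$ on the subsets of $\Omega$ has a unique Möbius expansion $G(A)=\sum_{J\subseteq A}\hat G(J)$. For a sampling rate $p$, define
$$D_I(G)=\sum_{J\supseteq I,\ J\text{ admissible}}p^{|J|}\,\hat G(J).$$
We think of $D_\emptyset(G)$ as the average of $G$ over subsamples, and of $D_I(G)$ as the joint influence of the records in $I$. Three facts are immediate from the definition.

- **(F1)** If $I$ is not admissible, then $D_I(G)=0$.
- **(F2)** Forbidding one more set $I$ subtracts $D_I(G)$ from $D_\emptyset(G)$.
- **(F3)** For $i\notin I$, the difference $D_I(G)-D_{I+i}(G)$ depends only on the values of $G$ on sets without $i$ and on the forbidden sets without $i$.

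**Lemma 3.1.** *Suppose that $\mathcal F$ has degree at most $\Delta$, where $\Delta\ge1$. Let $p=qr$, where $q=1/(4\Delta)$ and $0<r\le1/2$.*

*(a) There is a random set $A$ such that $D_\emptyset(G)=\mathbb E\,G(A)$ for all $G$. If $\mathcal F$ is empty, $A$ contains each index independently with probability $p$.*

*(b) If $0\le G\le1$, then $\sum_I(2r)^{-|I|}D_I(G)^2\le1$.*

*(c) If adding one index changes $G$ by at most $\Lambda$, then $|D_I(G)|\le r\Lambda$ for every nonempty $I$.*

### 3.2 Learners

A *pool* consists of $n$ cells of $L$ records each. Let $A$ be a set of indices in the pool. For each cell $t$, let $\hat P_{A,t}$ be the empirical distribution of the records of $A$ in that cell, or the uniform distribution if there are none. For a small $\rho>0$, put
$$\nu_{A,t}=(1-\rho)\hat P_{A,t}+\rho\,\mathrm{Unif}(\mathcal X),\qquad \nu_A=\nu_{A,1}\times\dots\times\nu_{A,n}.$$

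A *learner* has a pool, a forbidden family $\mathcal F$, and a *tilt* $V:\mathcal X^n\to\mathbb R$. Given a test $\tau$, define
$$Z(A,V)=\mathbb E_{z\sim\nu_A}e^{V(z)},\qquad G(A)=\frac{\mathbb E_{z\sim\nu_A}\big[\tau(z)e^{V(z)}\big]}{Z(A,V)}\in[0,1].$$
The learner's *prediction* is $a(\tau)=D_\emptyset(G)$.

Let $\Lambda=\log(k/\rho)$. Every $\nu_{A,t}$ takes values in $[e^{-\Lambda},1]$. Hence adding one index to $A$ changes $\log Z(A,V)$ by at most $\Lambda$, for any $V$.

Jensen's inequality gives $\log\mathbb E_{P^n}e^V\ge\bar V$. The next lemma says that a random pool nearly satisfies the same inequality, however large $V$ is.

**Lemma 3.2.** *Let $u\ge1$, $\rho=1/(2nu)$ and $pL\ge64u\Lambda^2$. Put $\Psi(V)=\mathbb E_A\log Z(A,V)$, where $A$ contains each index independently with probability $p$. If the pool is drawn i.i.d. from $P$, then for every fixed $V$ and every $y>0$,*
$$\Pr\big[\Psi(V)<\bar V-y/u\big]\le e^{2-y}.$$

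### 3.3 Our Algorithm

The server keeps learners at levels $0,1,\dots,h$. Level 0 has no records, so its $\nu$ is uniform on $\mathcal X^n$. The other levels have disjoint pools. *Link $j$* joins levels $j$ and $j+1$. Only the predictions of level 0 are released.

**Parameters.** Fix an integer $s\ge1$, the largest size of a forbidden set. Let $h$ be the least positive integer with $2^h\ge128h^2n\log k/\gamma^2$, and put
$$\eta=\frac{\gamma}{4h},\qquad M=2^h,\qquad T=2h(K+M),\qquad \xi=\log\frac{32T}{\beta},\qquad u=\frac{32\xi}{\eta^2}.$$
Thus $n\log k\le2^h\eta^2/8$. Take $\rho=1/(2nu)$ and $\Lambda=\log(k/\rho)$. For an integer $\theta$ chosen below, put
$$H=2^{s+16}\theta^4,\quad \lambda_\ell=H^{1-2^{\ell-1}},\quad w=\frac H{\lambda_s},\quad b=\frac{\xi^2}{\eta^2},\quad \Delta=\frac{s\,2^{s+2}}{\lambda_s},\quad q=\frac1{4\Delta}.$$
Note that $\lambda_1=1$ and $\lambda_{\ell+1}=\lambda_\ell^2/H$. Let $r$ be the largest number satisfying
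$$2bwr\le2^{-s}\lambda_s,\qquad r\Lambda\le\eta^2/64,\qquad bM(2wr)^{s+1}\le1. \tag{1}$$
Put $p=qr$, $L=\lceil64u\Lambda^2/p\rceil$ and $N=\lceil2/\varepsilon\rceil hnL$. Finally, $\theta$ is the least positive integer with
$$e^{\theta}\ge25M(nL)^s/(\beta\delta). \tag{2}$$
It exists because $L$ grows only polynomially in $\theta$.

**Scores.** Each pool stores an *energy* $E_J$ for every nonempty set $J$ of its indices. For $1\le|I|\le s$, the *score* of $I$ is
$$W_I=b\sum_{J\supseteq I,\ |J|\le s}w^{|J|}E_J .$$

> **Algorithm 1: The server**
>
> Draw $hnL$ of the $N$ records without replacement, and deal them at random into pools $1,\dots,h$. Start with all tilts and energies zero and all forbidden families empty.
>
> On receiving a test $\tau$:
>
> 1. **Scan.** For $j=0,\dots,h-1$ and $\sigma=\pm1$, toss a *check coin* with log-odds
> $$\tfrac{\xi}{\eta}\big(\sigma\,(a_{j+1}(\tau)-a_j(\tau))-2\eta\big).$$
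> Stop at the first heads. If there is none, answer $a_0(\tau)$ and wait for the next test.
> 2. **Correct.** If the heads occurred at $(j,\sigma)$, add $\sigma\eta\tau$ to $V_j$ and subtract $\sigma\eta\tau/2$ from $V_{j+1}$.
> 3. **Filter.** At each of the levels $j,j+1$ that has a pool, let $G$ be the function used in the check.
>    - Add $D_J(G)^2$ to $E_J$ for every nonempty $J$.
>    - For every admissible $I$ with $1\le|I|\le s$, toss a *filter coin* with log-odds $W_I/\lambda_{|I|}-2\theta$.
>    - Forbid all sets whose coins landed heads.
> 4. If this was the $M$-th correction of the session, halt. Otherwise return to step 1.

A session uses at most $T$ check coins and at most $2M(nL)^s$ filter coins. The numbers $D_I$ are defined for every forbidden family, so the algorithm is always well defined.

Call a filter coin *bad* if it lands heads when $W_I<\theta\lambda_{|I|}$, or tails when $W_I>3\theta\lambda_{|I|}$. Each coin is bad with conditional probability at most $e^{-\theta}$.

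**Lemma 3.3.** *As long as no filter coin of a pool has been bad:*

*(i) $W_I\le4\theta\lambda_{|I|}$ whenever $1\le|I|\le s$;*

*(ii) the forbidden family has degree at most $\Delta$;*

*(iii) the number of forbidden sets is at most the number of corrections involving the pool.*

*Proof.* We use induction on the corrections. By (ii), Lemma 3.1(b) applies to the next energy update. Since $2wr\le1$, that update increases $b\sum_{J\ne\emptyset}w^{|J|}E_J$ by at most
$$2bwr\le2^{-s}\lambda_s. \tag{3}$$

Before the update, an admissible $I$ has $W_I\le3\theta\lambda_{|I|}$, because its last coin, if any, landed tails. The score of an inadmissible $I$ does not change, by (F1). This proves (i).

For any index $i$, each set $J$ of size at most $s$ has at most $2^s$ subsets, so
$$\sum_{I\ni i}W_I\le2^sW_{\{i\}}\le2^{s+2}\theta. \tag{4}$$
Each forbidden set has score at least $\theta\lambda_s$. Hence at most $2^{s+2}/\lambda_s$ of them contain $i$, which proves (ii).

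After $m$ corrections, (3) gives $\sum_IW_I\le m\lambda_s$. This proves (iii). ∎

**Theorem 3.4.** *Algorithm 1 is $(\varepsilon,\delta)$-differentially private.*

The proof hides the coins of the sets that contain a given record. The bound on that record's score then limits its total effect on all the other coins.

**Theorem 3.5.** *Algorithm 1 is $(\gamma,\beta)$-accurate for $K$ tests.*

The proof shows that link $j$ is corrected at most $2^{h-j}/3$ times. In particular the top link is never corrected, so the top pool behaves like fresh data.

### 3.4 Theoretical Power

*Proof of Theorem 1.1.* Choose $s\ge1$ with $1/(s+1)\le c$. By Theorems 3.4 and 3.5, it remains to bound $N$. The quantities $h$, $\theta$, $H$, $w$, $1/\lambda_s$ and $1/q$ are $\tilde O_c(1)$. Also $\xi=\tilde O(\log K)$, $\Lambda=\tilde O(\log k)$ and $M=\tilde O(n\log k/\gamma^2)$. So (1) gives
$$\frac1r=\tilde O_c\!\left(\frac{\log^2K+\log k}{\gamma^2}+\Big(\frac{n\log k\log^2K}{\gamma^4}\Big)^{1/(s+1)}\right)=\tilde O_c\!\left(\frac{n^{c}\log k\log^2K}{\gamma^2}\right).$$
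Multiplying by $nu\Lambda^2/\varepsilon=\tilde O\big(n\log K\log^2k/(\varepsilon\gamma^2)\big)$ gives the result. ∎

The following is immediate from accuracy.

**Corollary 3.6.** *Suppose that each submitted test $\tau_t$ has level $\alpha_t$, and that its null hypothesis is rejected when the server's answer exceeds $\alpha_t+\gamma$. With probability at least $1-\beta$, no true null hypothesis is rejected during the session, and every test with power greater than $\alpha_t+2\gamma$ rejects.*

For example, $\gamma=1/3$ covers all public tests with level $0.05$ and power $0.8$.

Estimators can be handled in the same way. If $f(z)$ takes $R$ ordered values, then binary search with $\lceil\log_2R\rceil$ tests of the form $\mathbf 1\{f(z)\le y\}$ finds an approximate median of its sampling distribution. That is, it finds $y$ such that $\Pr[f\le y]$ and $\Pr[f\ge y]$ are both at least $1/2-\gamma$.

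## 4 Comparison to Subsample-and-Aggregate

The frameworks of [KSGB23, PB22, FS17] protect an entire block, and so does private multiplicative weights run on blocks. Call a server *block-private* if its records are divided in advance into blocks of some size $n'\ge n$, and Definition 2.3 holds for any two databases that agree outside one block.

**Theorem 4.1.** *Let $\varepsilon\le1$ and $\delta\le\varepsilon/(5\sqrt n)$. There are $n$ fixed $n$-sample tests, on a domain of size $2n$, for which every block-private $(0.01,0.01)$-accurate server has $N\log(2N)=\Omega(n^{3/2}/\varepsilon)$.*

For these tests, Theorem 1.1 needs only $\tilde O_c(n^{1+c}/\varepsilon)$ records. No choice of aggregator can close this gap.

## 5 Comparison to the Best Possible Server

**Theorem 5.1.** *Let $d\ge1$, $\varepsilon\le1$ and $\delta\le\varepsilon/(5\sqrt d)$. There are $d$ fixed $n$-sample tests, on a domain of size $2^d+1$, for which every $(\varepsilon,\delta)$-differentially private $(0.01,0.01)$-accurate server has $N=\Omega(n\sqrt d/\varepsilon)$.*

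The case $d=1$ shows that the dependence on $n$ and $\varepsilon$ in Theorem 1.1 is optimal, apart from the factor $n^c$. Large $d$ shows that a bound polylogarithmic in $K$ must grow polynomially with $\log k$.

The running time also cannot be made polynomial. If one-way functions exist, no server that runs in time polynomial in $N$ and $\log k$ accurately answers more than $O(N^2)$ adaptive queries. This holds even for $n=1$ and without privacy [HU14, SU15].

We do not know whether the factor $n^c$ can be replaced by a power of $\log n$, or whether a nearly linear bound holds with $\delta=0$.

## A Proofs

### A.1 Proofs for Section 3

#### Proof of Lemma 3.1

**Positivity.** Let $\mathcal H$ be any family of nonempty sets with degree at most $\Delta$. For a finite set $U$, let $Q_{\mathcal H}(U)$ be the sum of $(-q)^{|I|}$ over the $\mathcal H$-admissible sets $I\subseteq U$. Then $Q_{\mathcal H}(\emptyset)=1$. We claim that for $i\in U$,
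$$0<(1-2q)\,Q_{\mathcal H}(U-i)\le Q_{\mathcal H}(U)\le Q_{\mathcal H}(U-i). \tag{5}$$

We use induction on $|U|$, for all such families at once. If $\{i\}\in\mathcal H$, then $Q_{\mathcal H}(U)=Q_{\mathcal H}(U-i)$. Otherwise $\mathcal H'=\{F-i:F\in\mathcal H\}$ is a family of the same kind, and
$$Q_{\mathcal H}(U)=Q_{\mathcal H}(U-i)-q\,Q_{\mathcal H'}(U-i).$$
Obtain $U'$ from $U-i$ by deleting the at most $\Delta$ indices that share a set of $\mathcal H$ with $i$. The two families have the same admissible subsets of $U'$. Applying the induction hypothesis one index at a time gives
$$0<Q_{\mathcal H'}(U-i)\le Q_{\mathcal H'}(U')=Q_{\mathcal H}(U')\le(1-2q)^{-\Delta}Q_{\mathcal H}(U-i)\le2Q_{\mathcal H}(U-i).$$
This proves (5).

Now give each set $B\subseteq\Omega$ the mass
$$\sum_{J\supseteq B}(-1)^{|J\setminus B|}q^{|J|}\mathbf 1\{J\text{ admissible}\}.$$
This is zero if $B$ is inadmissible. Otherwise it equals $q^{|B|}Q_{\mathcal H}(\Omega\setminus B)$ with $\mathcal H=\{F\setminus B:F\in\mathcal F\}$, which is positive by (5). By Möbius inversion, these masses define a random set $B$ with
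$$\Pr[J\subseteq B]=q^{|J|}\mathbf 1\{J\text{ admissible}\}.$$

**(a)** Let $S$ contain each index independently with probability $r$, independently of $B$. Put $A=B\cap S$. Then $\mathbb E\,G(A)=\sum_J\Pr[J\subseteq A]\,\hat G(J)=D_\emptyset(G)$. If $\mathcal F$ is empty, then $\Pr[J\subseteq A]=p^{|J|}$ for all $J$, so the indices are sampled independently.

**(b)** Let $g(S)=\mathbb E_B\,G(B\cap S)$ and $\chi_I(S)=\prod_{i\in I}(\mathbf 1\{i\in S\}-r)$. Substituting $\mathbf 1\{J\subseteq S\}=\sum_{I\subseteq J}r^{|J|-|I|}\chi_I(S)$ into the Möbius expansion gives
$$g=\sum_Ir^{-|I|}D_I(G)\,\chi_I .$$
The $\chi_I$ are orthogonal, and $\mathbb E\chi_I^2=(r(1-r))^{|I|}\ge(r/2)^{|I|}$. So (b) follows from $\mathbb Eg^2\le1$.

**(c)** The coefficient of $\chi_I$ in $g$ is also
$$\mathbb E_S\sum_{J\subseteq I}(-1)^{|I\setminus J|}g\big((S\setminus I)\cup J\big).$$
Adding one index changes $g$ by at most $\Lambda$. Pairing the terms therefore bounds this coefficient in absolute value by $2^{|I|-1}\Lambda$. Hence $|D_I(G)|\le r(2r)^{|I|-1}\Lambda\le r\Lambda$. ∎

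#### Proof of Lemma 3.2

**One cell.** Let $\nu=\nu_{A,t}$, and write $\nu f=\mathbb E_\nu f$. We first show that for every $f:\mathcal X\to(0,\infty)$,
$$\mathbb E\,(\nu f)^{-u}\le e^{2/n}\exp(-u\,\mathbb E_P\log f). \tag{6}$$
The expectation on the left is over both the records and $A$.

Scale $f$ so that $\mathbb E_P\log f=0$. Then $\max f\ge1$, so
$$\nu f\ge e^{-\Lambda}\max f\ge e^{-\Lambda}.$$
If $\max f\ge e^\Lambda$, then $\nu f\ge1$ and (6) holds. We may therefore assume $\log f\le\Lambda$. Note that $\Lambda\ge1$.

For $0\le v\le1/(4\Lambda)$ and $y\le\Lambda$,
$$\exp(-ve^y)\le e^{-v}(1-vy).$$
Indeed, where $ve^y\le1$ the left side is concave in $y$, and the right side is its tangent at $0$. Elsewhere the left side is below $1/e$, while the right side is at least $\frac34e^{-1/4}>1/e$. Taking $y=\log f$ and averaging gives $\mathbb E_Pe^{-vf}\le e^{-v}$.

Condition on $A$ having $m\ge32u\Lambda^2$ indices in the cell. Let $Y=\nu f/(1-\rho)$. Then $Y\ge e^{-\Lambda}$, and $Y$ is at least the average of $f$ over $m$ independent records. Hence
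$$\mathbb Ee^{-yY}\le e^{-y}\qquad\text{for }0\le y\le y_0:=8u\Lambda .$$
We use the identity
$$Y^{-u}=\frac1{\Gamma(u)}\int_0^\infty y^{u-1}e^{-yY}\,dy .$$
The range $y\le y_0$ contributes at most $1$ in expectation. For $y>y_0$ we have $e^{-yY}\le e^{-y_0Y/2}\exp(-ye^{-\Lambda}/2)$. So that range contributes at most $e^{-y_0/2}(2e^\Lambda)^u\le e^{-2u\Lambda}$.

By the Chernoff bound, the event $m<32u\Lambda^2$ has probability at most $e^{-8u\Lambda^2}$. On that event we still have $Y^{-u}\le e^{u\Lambda}$. Altogether,
$$\mathbb EY^{-u}\le1+2e^{-2u\Lambda}\le1+\rho\le e^{1/n}.$$
Since $(1-\rho)^{-u}\le e^{2\rho u}=e^{1/n}$, this proves (6).

**All cells.** Let $V^{(t)}(z_{t+1},\dots,z_n)$ be the average of $V$ over its first $t$ coordinates under $P$. Let $Z_t$ be the mean of $\exp V^{(t)}$ under $\nu_{A,t+1}\times\dots\times\nu_{A,n}$. Thus $Z_0=Z(A,V)$ and $Z_n=e^{\bar V}$.

We can write $Z_{t-1}=\nu_{A,t}f$, where $f(z_t)$ is the mean of $\exp V^{(t-1)}(z_t,\cdot)$ under the later factors. The function $f$ is independent of cell $t$. Convexity of log-sum-exp gives $\mathbb E_P\log f\ge\log Z_t$. So (6) yields
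$$\mathbb EZ_{t-1}^{-u}\le e^{2/n}\,\mathbb EZ_t^{-u}.$$
Iterating, $\mathbb E\,Z(A,V)^{-u}\le e^{2-u\bar V}$. Jensen's inequality over $A$ gives $\mathbb Ee^{-u\Psi(V)}\le e^{2-u\bar V}$, and Markov's inequality finishes the proof. ∎

#### Proof of Theorem 3.4

We begin with a bound for one coin, in which only heads is charged.

**Lemma A.1.** *Let $B$ be the indicator of heads for a coin. Let $R$ be the likelihood ratio of its outcome against a second coin, whose log-odds are smaller by $d\in\mathbb R$. If $t\ge1$ and $|td|\le1/4$, then*
$$\mathbb E\big[R^te^{-4t^2d^2B}\big]\le1 .$$

*Proof.* Let $\pi=\Pr[B=1]$ and $y=td$. Then $R=e^{dB}(1-\pi+\pi e^{-d})$. So the expectation equals
$$\big(1-\pi+\pi e^{y-4y^2}\big)\big(1-\pi+\pi e^{-d}\big)^t\le\exp\Big(\pi\big[e^{y-4y^2}-1-t(1-e^{-d})\big]\Big).$$
For $z=y-4y^2$ we have $|z|\le2|y|\le1/2$. Hence $e^z-1\le z+\frac34z^2\le y-y^2$. Also $t(1-e^{-d})\ge t(d-d^2)\ge y-y^2$. So the bracket is at most zero. ∎

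By Theorem 2.4, it suffices to prove $(1,\delta)$-privacy once the records have been dealt into pools. Fix the analyst's randomness, the records, and an index $i$ in one pool. The session is then a finite sequence of coin tosses. Unless stated otherwise, sets, scores and bad coins below refer to the pool of $i$.

**A reference process.** Call the filter coins of sets containing $i$ *hidden*. Call every other coin of the session *visible*.

In the reference process, hidden coins are tossed by the same rule as in Algorithm 1. The log-odds of visible coins are computed with each $D_J$ of this pool replaced by
$$D_J^-=\begin{cases}D_J-D_{J+i}&\text{if }i\notin J,\\[2pt] 0&\text{if }i\in J.\end{cases}$$
This replacement is made in the predictions and in every term of the energies.

By (F3), the reference log-odds of a visible coin depend only on the earlier visible outcomes and on the records other than $i$. The same is true of which visible coin is tossed next. The visible outcomes determine the transcript. Therefore *the reference distribution of the transcript does not depend on record $i$.*

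The two processes have the same possible histories. For a coin in a given history, let $d$ be the difference between its log-odds in the two processes. We continue to write $E_J$ and $W_I$ for the values that Algorithm 1 computes from the history. Lemma 3.3 is a statement about histories, so it applies to both processes.

**Claim.** *Until a bad coin occurs, the next coin has $d^2\le1/(128\theta^2)$. Moreover, the sum of $d^2$ over all coins that have landed heads is at most $1/(128\theta^2)$.*

Only two kinds of coins can have $d\ne0$.

*Check coins involving the pool.* Here $d^2=bD_{\{i\}}(G)^2$. By Lemma 3.1(b) and (1), this is at most $2br\le1/H$. Each heads is followed by an energy update, so the sum over heads is
$$bE_{\{i\}}\le W_{\{i\}}/w\le4\theta/H .$$

*Filter coins of sets $I$ with $i\notin I$.* Let $\ell=|I|$, and define
$$X_I=\frac{W_{I+i}}{\lambda_\ell},\qquad Y_I=\frac b{\lambda_\ell}\sum_{J\supseteq I,\ i\notin J,\ |J|\le s}w^{|J|}E_{J+i},$$
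with $X_I=0$ when $\ell=s$.

Let $v$ be the vector with entries $(bw^{|J|}/\lambda_\ell)^{1/2}D_J$, indexed by the past energy updates and by the sets $J$ in the last sum. Define $v'$ in the same way with $D_{J+i}$ in place of $D_J$. Then
$$d=X_I+\|v\|^2-\|v-v'\|^2,\qquad \|v\|^2\le4\theta,\qquad \|v'\|^2=Y_I .$$
It follows that $|d|\le X_I+Y_I+4\sqrt{\theta Y_I}$.

By Lemma 3.3(i) and the identity $\lambda_{\ell+1}=\lambda_\ell^2/H$, we have $X_I^2\le(4\theta/H)W_{I+i}$ for $\ell<s$. So (4) gives
$$\sum_IX_I^2\le\frac{16\cdot2^{s}\theta^2}{H}.$$

Next, each $J$ appears in at most $2^s$ of the sums $Y_I$. The energies of sets of size $s+1$ are not part of any score, but by Lemma 3.1(b) they total at most $M(2r)^{s+1}$. Using (1),
$$\sum_IY_I\le\frac{2^s}{\lambda_sw}\Big(W_{\{i\}}+bM(2wr)^{s+1}\Big)\le\frac{5\cdot2^s\theta}{H}.$$

In particular $Y_I\le1$, and so $d^2\le2X_I^2+50\theta Y_I$. The quantities $X_I$ and $Y_I$ never decrease, and each set lands heads at most once. Thus the sum of $d^2$ over heads of both kinds is at most
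$$\frac{(32+250+4)\,2^s\theta^2}{H}\le\frac1{128\theta^2}.$$
The same estimates bound each single $d^2$. This proves the claim.

**Comparing the processes.** Draw the history from either process, and let $R$ be its likelihood ratio against the other one.

Take $t=2\theta$. By the claim and Lemma A.1,
$$R^t\exp\Big(-4t^2\sum_{\text{heads}}d^2\Big),$$
stopped at the first bad coin, is a nonnegative supermartingale. By Markov's inequality,
$$\Pr\big[\text{no bad coin, and }R>e^{1/2}\big]\le e^{-\theta+1/8}\le e^{1-\theta}.$$

Until a bad coin occurs we have $|d|\le1$. So in either process, each filter coin is the first bad one with probability at most $e^{1-\theta}$.

Therefore the probability of any event in one process is at most $e^{1/2}$ times its probability in the other, plus
$$\delta_1=\big(2M(nL)^s+1\big)e^{1-\theta}.$$
By (2), $\delta_1\le\delta/3$.

If $\mathbf x$ and $\mathbf x'$ differ only in record $i$, they have the same reference distribution of transcripts. Passing through that distribution gives
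$$\Pr_{\mathbf x}[\mathcal E]\le e\Pr_{\mathbf x'}[\mathcal E]+(1+e^{1/2})\delta_1\le e\Pr_{\mathbf x'}[\mathcal E]+\delta .\qquad∎$$

#### Proof of Theorem 3.5

The pools are independent samples from $P$. Let $M_j$ be the number of corrections on link $j$ during the session, with $M_h=0$. For $j\ge1$, level $j$ takes part in $m_j=M_{j-1}+M_j$ corrections. Let $\Psi_j$ be the function of Lemma 3.2 for pool $j$.

**A good event.** We show that, with probability at least $1-\beta$, all of the following hold.

- **(E1)** No filter coin is bad.
- **(E2)** Each check coin that lands heads has $\sigma(a_{j+1}-a_j)\ge\eta$. Each one that lands tails has $\sigma(a_{j+1}-a_j)\le3\eta$.
- **(E3)** For each $j\ge1$, the final tilt satisfies $\Psi_j(V_j)\ge\bar V_j-(m_j+1)\eta^2/32$.
- **(E4)** If $m_h=0$, then $\Psi_h(\pm\eta\tau)\ge\pm\eta\bar\tau-\eta^2/32$ for every submitted test $\tau$.

By (2), (E1) fails with probability at most $\beta/2$. By a union bound, (E2) fails with probability at most $Te^{-\xi}$.

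For (E3), generate all coins from independent uniform variables. Fix these variables, the analyst's randomness, and every pool except pool $j$.

Number the check coins in order. Suppose that we are given the list of those checks involving level $j$ that land heads. We can then replay the analyst and all the other levels, and compute the final $V_j$, without looking at pool $j$. So each possible list determines a tilt that does not depend on pool $j$, and the true list determines the true tilt.

There are at most $T^m$ lists of length $m$. Apply Lemma 3.2 to each with $y=(m+1)\xi$, and recall that $\xi/u=\eta^2/32$. The probability that (E3) fails at level $j$ is at most
$$\sum_{m\ge0}T^me^{2-(m+1)\xi}\le2e^{2-\xi}.$$

For (E4), the replay with $j=h$ and the empty list produces at most $K$ tests that do not depend on pool $h$. If $m_h=0$, these are the submitted tests. So Lemma 3.2 bounds the failure probability by $2Ke^{2-\xi}$.

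The failure probabilities of (E2)–(E4) sum to at most $16Te^{-\xi}=\beta/2$. Assume from now on that (E1)–(E4) hold. In particular, Lemmas 3.1 and 3.3 apply throughout the session.

**Few corrections.** Define
$$\Phi_j=D_\emptyset\big(\log Z_j(\cdot,V_j)\big)-\bar V_j,\qquad \Phi=\sum_{j=0}^h2^j\Phi_j ,$$
where $D_\emptyset$ uses the current forbidden family of level $j$. Initially $\Phi=0$.

By Hoeffding's lemma, for every $A$ and every real $v$,
$$\log Z(A,V+v\tau)\le\log Z(A,V)+vG(A)+v^2/8. \tag{7}$$
By Lemma 3.1(a), we may average this inequality with $D_\emptyset$. Step 2 on link $j$ therefore changes $\Phi$ by at most
$$2^j\Big(\sigma\eta(a_j-\bar\tau)+\frac{\eta^2}8\Big)+2^{j+1}\Big(-\frac{\sigma\eta}2(a_{j+1}-\bar\tau)+\frac{\eta^2}{32}\Big).$$
The unknown value $\bar\tau$ cancels. By (E2), what remains is at most $-\frac34\,2^j\eta^2$.

Level $j$ forbids at most $m_j$ sets, by Lemma 3.3(iii). Add them one at a time. By (F2) and Lemma 3.1(c), each changes $\Phi_j$ by at most $r\Lambda\le\eta^2/64$. Writing $\Sigma=\sum_j2^jM_j$, at the end of the session we have
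$$\Phi\le-\frac34\eta^2\Sigma+\frac{\eta^2}{64}\sum_{j\ge1}2^jm_j. \tag{8}$$

We now bound $\Phi$ from below. Since $\nu$ is uniform at level 0,
$$\Phi_0\ge-n\log k\ge-2^h\eta^2/8.$$
For $j\ge1$, the same use of (F2) and Lemma 3.1(c), now with the final tilt, shows that $D_\emptyset(\log Z_j(\cdot,V_j))$ is within $m_j\eta^2/64$ of $\Psi_j(V_j)$. So (E3) gives
$$\Phi_j\ge-\frac{(m_j+1)\eta^2}{32}-\frac{m_j\eta^2}{64}.$$

Combine these bounds with (8), and use $\sum_{j\ge1}2^jm_j\le3\Sigma$. After dividing by $\eta^2$, we obtain
$$\frac34\Sigma\le\frac{2^h}8+\frac3{16}\Sigma+\frac{2^h}{16},\qquad\text{that is,}\qquad\Sigma\le\frac{2^h}3 .$$
Hence there are fewer than $M$ corrections, and the server answers every test. Also $2^{h-1}M_{h-1}\le2^h/3$, which forces $m_h=M_{h-1}=0$.

**The answers.** Since $m_h=0$, level $h$ always has zero tilt and no forbidden sets. By (7) and (E4), every submitted test satisfies
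$$\pm\eta\bar\tau-\frac{\eta^2}{32}\le\Psi_h(\pm\eta\tau)\le\pm\eta\,a_h(\tau)+\frac{\eta^2}8 .$$
Thus $|a_h(\tau)-\bar\tau|\le\eta$.

A test is answered only after a scan with no heads. At that point (E2) gives $|a_{j+1}(\tau)-a_j(\tau)|\le3\eta$ for all $j$. Therefore
$$|a_0(\tau)-\bar\tau|\le(3h+1)\eta\le\gamma.\qquad∎$$

### A.2 Proofs for Sections 4 and 5

Both lower bounds use the fingerprinting bound, in the explicit form proved in [KU20, Section 3.2].

> Let $\varepsilon\le1$ and $\delta<1/(96m)$. For every $(\varepsilon,\delta)$-differentially private estimator $\hat\mu$ that uses $m$ rows, some product distribution on $\{\pm1\}^d$ with mean $\mu$ has
> $$\mathbb E\|\hat\mu-\mu\|_2^2\ge\min\Big\{\frac d6,\ \frac{d^2}{2304\,\varepsilon^2m^2}\Big\}.$$

Consequently, if $\delta\le\varepsilon/(5\sqrt d)$ and the error is below $d/6$ for all $\mu$, then
$$m\ge\frac{\sqrt d}{20\varepsilon}. \tag{9}$$

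In each proof we build a database for the server from the rows. The construction runs out of rows with probability at most $0.01$, on an event that does not depend on their values. In that case we output $\hat\mu=0$. With an unlimited supply of rows, the database would be exactly i.i.d., and the tests would satisfy
$$\bar\tau_t=\kappa\,\frac{1+\mu_t}2,\qquad\text{where }\kappa=1-(1-1/n)^n\ge\frac12 .$$
We solve for $\mu_t$ using the server's answers and clip to $[-1,1]$. A $(0.01,0.01)$-accurate server then gives
$$\mathbb E\|\hat\mu-\mu\|_2^2\le d\,(0.04^2+4\cdot0.02)<d/6 .$$
It remains to describe the two constructions and check that they are private.

*Proof of Theorem 4.1.* Take $d=n$ and $\mathcal X=\{1,\dots,n\}\times\{\pm1\}$. Each record has a uniform label $t$ and a sign with mean $\mu_t$. The test $\tau_t$ rejects if label $t$ occurs and its first occurrence has sign $+1$.

Allot $R=\lceil6n'/n+\log_2(100N)\rceil$ separate rows to each block, and draw the labels. The $j$-th occurrence of label $t$ in a block takes its sign from coordinate $t$ of that block's $j$-th row.

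By the Chernoff bound, a given label occurs more than $R$ times in a given block with probability at most $2^{-R}$. There are at most $N$ such pairs, so we run out of rows with probability at most $0.01$.

Each row affects only one block. The estimator is therefore $(\varepsilon,\delta)$-differentially private. It uses $m=RN/n'=O(N\log(2N)/n)$ rows, and (9) gives the result. ∎

*Proof of Theorem 5.1.* Take $\mathcal X=\{\bot\}\cup\{\pm1\}^d$. Each record is a new row with probability $1/n$, and is $\bot$ otherwise. The test $\tau_t$ rejects if some record differs from $\bot$ and the first such record has $t$-th coordinate $+1$.

By Markov's inequality, $m=\lfloor100N/n\rfloor$ rows suffice with probability at least $0.99$. Each row affects only one record, so the estimator is $(\varepsilon,\delta)$-differentially private. By (9), $N\ge n\sqrt d/(2000\varepsilon)$. ∎
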